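\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Jac}{\mathrm{Jac}}
\newcommand{\WD}{\mathrm{WD}}
\newcommand{\alb}{\mathrm{alb}}

\begin{document}

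\title[The Drinfeld--Vl\u{a}du\c{t} bound in higher dimensions]
{Varieties with many rational points\\ and the Drinfeld--Vl\u{a}du\c{t} bound}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We determine, in terms of Ihara's constant $A(q)$, the asymptotically
largest number of rational points on smooth projective surfaces over
$\F_q$ whose Betti numbers grow in any prescribed ratio. This solves
Tsfasman's asymptotic problem for surfaces when $q$ is a square, and
shows for every $q$ that it is equivalent to the problem for curves.
In every dimension we also compute the upper limit of the number of
rational points divided by the sum of the Betti numbers. The proof
combines the Hodge index theorem with sumset estimates for Frobenius
eigenvalues.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
Fix a finite field $\F_q$. By a \textit{variety} we mean a smooth,
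projective, geometrically irreducible variety over $\F_q$. For a
variety $X$, write $H^i(X)$ for the $\ell$-adic cohomology of
$X\otimes\overline{\F}_q$, write $h^i(X)$ for its dimension, and put
$h(X)=\sum_i h^i(X)$. The trace formula and Deligne's theorem
\cite{WeilI} give the \textit{Weil--Deligne bound}
$$
\#X(\F_q)\leq \WD(X):=\sum_i q^{i/2}h^i(X).
$$
We want to know how large $\#X(\F_q)$ can really be when $q$ and
$d=\dim X$ are fixed and $h(X)\to\infty$.

For curves the answer is recorded by \textit{Ihara's constant}
$$
A(q)=\limsup_{g(C)\to\infty}\frac{\#C(\F_q)}{g(C)},
$$
where $g(C)$ is the genus. Drinfeld and Vl\u{a}du\c{t} \cite{DV}
proved that $A(q)\leq\sqrt q-1$, which is less than half of what
Weil's bound allows. When $q$ is a square, modular curves show that
equality holds \cite{Ihara}, \cite{TVZ}. For other $q$ the value of
$A(q)$ is unknown, but it is positive \cite{SerreRP}; see also
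\cite{BBGS}.

The study of the same question for $d\geq 2$ was begun by Tsfasman
\cite{Tsfasman}. For surfaces it has two parameters,
$$
x(X)=\frac{h^1(X)}{h^1(X)+h^2(X)},\qquad
y(X)=\frac{\#X(\F_q)}{h^1(X)+h^2(X)}.
$$
Let $y_q(x)$ be the supremum of $\limsup y(X_j)$ over all sequences
of surfaces with $h(X_j)\to\infty$ and $x(X_j)\to x$. The problem is
to find the function $y_q$ on $[0,1]$. Tsfasman gave upper and lower
bounds for it, and Lachaud and Tsfasman \cite{LT} improved the upper
ones. A wide gap remained; see Tsfasman's account in
\cite[$\S$2]{GRRT}. The question of how large $\#X(\F_q)/h(X)$ can be
in dimension $d$ was taken up again by Papikian \cite{Papikian}, who
computed the limit of this ratio for modular varieties of
$\mathcal{D}$-elliptic sheaves.

The difficulty lies in $H^1$. Its dual $H^{2d-1}$ carries the largest
weight among the cohomology groups that can grow, and for $d\geq 2$ it
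is not clear which Frobenius eigenvalues can occur there. We show
that, asymptotically, varieties of higher dimension offer nothing in
this respect beyond what curves offer.

\subsection{Main results}
For $d\geq 2$ put
$$
a_d(q)=\frac{A(q)}{2}\cdot\frac{1+q+\cdots+q^{d-1}}{d},\qquad
b_d(q)=\frac{q+q^2+\cdots+q^{d-1}}{d-1}.
$$
For a variety $X$ of dimension $d$ put $\kappa(X)=d\cdot h^1(X)/h(X)$.
This number lies in $[0,1]$ by the hard Lefschetz theorem.

\begin{thm}\label{thm-main}
Fix $q$, $d\geq 2$ and $\kappa\in[0,1]$. If $\{X_j\}$ is a sequence of
$d$-dimensional varieties over $\F_q$ with $h(X_j)\to\infty$ and
$\kappa(X_j)\to\kappa$, then
\begin{equation}\label{eq-main}
\limsup_{j\to\infty}\frac{\#X_j(\F_q)}{h(X_j)}\leq
\kappa\, a_d(q)+(1-\kappa)\,b_d(q).
\end{equation}
For every $q$, $d$ and $\kappa$ there is such a sequence for which
$\#X_j(\F_q)/h(X_j)$ converges to the right-hand side.
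\end{thm}

For surfaces the inequality reads
\begin{equation}\label{eq-surf}
\#X(\F_q)\leq \frac{(q+1)A(q)}{2}\,h^1(X)+q\,h^2(X)+o(h(X)),
\end{equation}
and it is attained for every ratio $h^1:h^2$. This answers Tsfasman's
question.

\begin{cor}\label{cor-surf}
For every $q$ and every $x\in[0,1]$,
$$
y_q(x)=\frac{(q+1)A(q)}{2}\,x+q\,(1-x).
$$
If $q$ is a square, then $y_q(x)=\frac12(q+1)(\sqrt q-1)x+q(1-x)$.
\end{cor}

We also obtain the analogue of Ihara's constant in every dimension.

\begin{cor}\label{cor-Ihara}
As $X$ runs over the varieties of dimension $d\geq 2$ over $\F_q$,
$$
\limsup_{h(X)\to\infty}\frac{\#X(\F_q)}{h(X)}=\max\{a_d(q),\,b_d(q)\}.
$$
Suppose $A(q)\geq 4$. Then the maximum is $a_d(q)$, and in any sequence
attaining it all but finitely many $X_j$ map onto curves $C_j$ such that
$H^1(C_j)\cong H^1(X_j)$ and $\#C_j(\F_q)/g(C_j)\to A(q)$.
\end{cor}

Thus for a square $q\geq 25$ the upper limit equals
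$$
\frac{\sqrt q-1}{2}\cdot\frac{q^d-1}{d(q-1)}.
$$
The upper limit of $\WD(X)/h(X)$ is the same expression with $\sqrt q$
in place of $(\sqrt q-1)/2$; see $\S$\ref{ss-end}. So the loss found by
Drinfeld and Vl\u{a}du\c{t} is exactly the same in all dimensions.

These results follow from a dichotomy for $H^1$. A \textit{pencil} on
$X$ is a morphism $f:X\to C$ onto a smooth projective curve, defined
over $\F_q$, with $f_\ast\mathcal{O}_X=\mathcal{O}_C$. Let $g(X)$ be the
largest genus of such a curve $C$, and put $g(X)=0$ if there is none.

\begin{thm}\label{thm-H1}
Let $\{X_j\}$ be a sequence of varieties of dimension $\geq 2$ over
$\F_q$ with $h(X_j)\to\infty$.
\begin{enumerate}
\item[(i)] If $g(X_j)/h(X_j)$ is bounded away from $0$, then
$h^1(X_j)-2g(X_j)$ is bounded.
\item[(ii)] If $g(X_j)/h(X_j)\to 0$, then for every $n\geq 1$
$$
\Tr(\Frob_q^n\mid H^1(X_j))=o(h(X_j)).
$$
\end{enumerate}
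\end{thm}

The substance is in (ii). In particular, suppose $H^1$ makes up a
positive proportion of the cohomology. Then, along a subsequence,
either it comes from a single curve up to a bounded error, or the
Frobenius eigenvalues on it become uniformly distributed on their circle.

\begin{rem}
We prove nothing new about $A(q)$ itself, so for non-square $q$ the
answers above contain an unknown constant. Corollary \ref{cor-surf}
shows that this cannot be avoided. For $d\geq 3$ we prescribe only the
proportion of $H^1$. The problem with all ratios of Betti numbers
prescribed is not solved here.
\end{rem}

\subsection{Explicit formulae and irrational pencils}
The upper bounds of \cite{Tsfasman} and \cite{LT} come from the Riemann
hypothesis and the non-negativity of the numbers of closed points. These
facts alone cannot give (\ref{eq-surf}). Indeed, put
$c_n=q^{-n/2}(q^n+1)^{-1}$ and $\gamma=(2\sum_{n\geq1} c_n)^{-1}$. Then
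$1-2\gamma\sum c_n\cos nt$ is a probability density with respect to
$dt/2\pi$. Surfaces with $h^2=o(h^1)$ whose Frobenius angles on $H^1$
followed this density would have $(\gamma+o(1))h^1$ points over each
$\F_{q^n}$, which violates no positivity condition. But
$\gamma>\frac12(q+1)(\sqrt q-1)$. For example, $\gamma=4.27\ldots$ when
$q=4$, whereas $y_4(1)=2.5$.

The extra input we use is the cup product. Over $\C$, the theorem of
Castelnuovo and de Franchis and its extension by Catanese
\cite{Catanese} say that vanishing cup products in degree one come from
pencils. This yields inequalities between cohomological invariants of
varieties without such pencils; see \cite{PP} for a higher-dimensional
version. We follow the same principle, although we use no theorem from
characteristic zero. A linear inequality between $h^1$ and $h^2$ would
not be enough, since Theorem \ref{thm-main} concerns every ratio
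$h^1:h^2$.

Two other ingredients have clear precedents. The use of the Hodge index
theorem to detect pencils is classical; cf. \cite{Totaro}. Lemma
\ref{lem-mult} adapts a standard argument with explicit formulae; cf.
\cite{LT}, \cite{SerreJAMS}. The varieties which attain (\ref{eq-main})
are also standard. They are blow-ups of products, and products are
already used in \cite{Tsfasman}.

\subsection{Outline of the proof}
In Section \ref{sec-pencil} we show that a pencil of large genus
accounts for almost all of $H^1$. This gives Theorem \ref{thm-H1}(i).
For part (ii) we sort the eigenvalues $\lambda$ on $H^1$ by their degree
over $\Q$ and by their \textit{stable degree}, the number of conjugates
of $\lambda$ up to roots of unity.

Section \ref{sec-num} contains two facts about algebraic numbers. First,
in a Galois-stable set with few products all elements have small stable
degree. Second, an eigenvalue of large degree and small stable degree
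has small trace relative to its degree.

In Section \ref{sec-cup} we show that, in the absence of a large pencil,
few eigenvalues have large stable degree. Tate's theorem attaches a real
nef divisor class to each Frobenius eigenvector. The Hodge index theorem
then shows that, apart from a pattern of exceptions which we can
control, products of eigenvalues on $H^1$ are eigenvalues on $H^2$. By
the first fact, eigenvalues of large stable degree have too many
products to be numerous.

In Section \ref{sec-asym} we dispose of the finitely many eigenvalues of
small degree, using $\#X(\F_{q^n})\geq 0$, and complete the proofs.

\section{Notation}

\subsection{}
Let $k=\overline{\F}_q$, and let $\ell$ be a prime not dividing $q$. We
fix an isomorphism $\Qb_\ell\cong\C$ and regard
$H^i(X)=H^i(X\otimes k,\Qb_\ell)$ as a complex vector space. The
geometric Frobenius $\Frob_q$ acts on it. We also fix a basis of
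$\Qb_\ell(1)$, so that divisor classes lie in $H^2(X)$. We view $\Qb$ as
a subfield of $\C$ and put $\cG=\Gal(\Qb/\Q)$.

A \textit{Weil number} is an algebraic integer $\lambda$ all of whose
conjugates have absolute value $\sqrt q$. It satisfies
$\bar\lambda=q/\lambda$. There are finitely many Weil numbers of each
degree.

\subsection{}\label{ss-Hodge}
Throughout, $X$ is a variety of dimension $d\geq 2$, and
$\eta\in H^2(X)$ is the class of a very ample divisor over $\F_q$. For
$u,u'\in H^2(X)$ put
$$
\langle u,u'\rangle=u\cup u'\cup\eta^{d-2}\in H^{2d}(X)=\C.
$$
The Hodge index theorem, applied on a smooth linear section of
dimension two, says the following: if $u$ is a real linear combination
of divisor classes and $\langle u,\eta\rangle=0$, then
$\langle u,u\rangle\leq 0$.

\subsection{}
Let $\cA$ be the Albanese variety of $X$. Torsors under $\cA$ over
$\F_q$ are trivial by Lang's theorem, so there is an Albanese morphism
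$\alb:X\to\cA$ over $\F_q$. We use it to identify $V:=H^1(\cA)$ with
$H^1(X)$. Recall that $H^2(\cA)=\bigwedge^2V$.

Let $\Lambda$ be the set of eigenvalues of $\Frob_q$ on $V$. These are
Weil numbers. For $\lambda\in\Lambda$ let $V_\lambda$ be the eigenspace
and $m(\lambda)$ its dimension. The action of $\Frob_q$ on $V$ is
semisimple and its characteristic polynomial has integer coefficients.
Hence $\Lambda$ and the function $m$ are $\cG$-invariant. Put
$$
t_n(X)=\Tr(\Frob_q^n\mid H^1(X))=\sum_{\lambda\in\Lambda}m(\lambda)\lambda^n.
$$
For $\nu\in\C$ let $m_2(\nu)$ be the multiplicity of $\nu$ as a root of
the characteristic polynomial of $\Frob_q$ on $H^2(X)$.

\subsection{}\label{ss-Tate}
Let $E\subset\End(V)$ be the image of $\End_{\F_q}(\cA)\otimes\Q$, acting
by pull-back. It is a $\Q$-algebra containing $\Frob_q$. Write
$E_L=E\otimes_\Q L$ for a field $L\subset \C$. Tate's theorem \cite{Tate}
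states that
$$
E_\C=\prod_{\lambda\in\Lambda}\End(V_\lambda).
$$

\section{Pencils}\label{sec-pencil}

A pencil $f:X\to C$ induces a Frobenius-equivariant injection
$f^\ast:H^1(C)\to H^1(X)$. The following proposition bounds its
cokernel. Over $\C$ it is a familiar consequence of the Leray spectral
sequence. We give a proof which does not require the general fibre to be
smooth.

\begin{prop}\label{prop-pencil}
If $f:X\to C$ is a pencil and $C$ has genus $g$, then
$$
2g\cdot\bigl(h^1(X)-2g\bigr)\leq h^2(X).
$$
\end{prop}

\begin{proof}
We work over $k$. Let $\varphi\in H^2(X)$ be the common class of the
fibres of $f$, and consider the alternating form
$$
\omega(w,w')=\langle w\cup w',\varphi\rangle
$$
on $H^1(X)$. We claim that its rank is at least $h^1(X)-2g$.

Cut a fibre by $d-2$ general hyperplanes. This gives an effective
$1$-cycle $\sum n_iZ_i$ of class $\varphi\cup\eta^{d-2}$. Let
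$\widetilde Z_i$ be the normalization of $Z_i$, let
$J=\prod\Jac(\widetilde Z_i)$, and let $\cB\subset\cA$ be the image of
the homomorphism $J\to\cA$ induced by $\alb$. The restriction map
$H^1(X)\to\bigoplus H^1(\widetilde Z_i)$ is the map on Tate modules
induced by the dual homomorphism $\cA^\vee\to J$, whose image has
dimension $\dim\cB$. Up to sign, $\omega$ is the pull-back of the Weil
pairing of a polarization on $J$, namely the one which is $n_i$ times the
principal polarization on the $i$-th factor. A polarization restricts to
a polarization on every abelian subvariety. Hence $\omega$ has rank
$2\dim\cB$.

The composite $u:X\to\cA/\cB$ is constant on each $Z_i$. So if $\theta'$
is an ample class on $\cA/\cB$, then
$\langle u^\ast\theta',\varphi\rangle=0$. Each irreducible component $Y$
of each fibre of $f$ satisfies $\langle u^\ast\theta',[Y]\rangle\geq 0$,
with equality only if $u$ is constant on $Y$. Therefore $u$ is constant
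on all these components, and hence on the fibres, which are connected.
Since $f_\ast\mathcal{O}_X=\mathcal{O}_C$, the morphism $u$ factors
through $f$. As $u^\ast$ is injective on $H^1$, we get
$\dim(\cA/\cB)\leq g$. This proves the claim.

Choose a subspace $W\subset H^1(X)$ of dimension $2\dim\cB$ on which
$\omega$ is non-degenerate. For $v,v'\in H^1(C)$ we have
$f^\ast v\cup f^\ast v'=(v,v')\varphi$, where $(\ ,\ )$ is the
Poincar\'e pairing on $C$. Thus for $w,w'\in W$
$$
\langle f^\ast v\cup w,\ f^\ast v'\cup w'\rangle=-(v,v')\,\omega(w,w').
$$
The right-hand side defines a non-degenerate form on $H^1(C)\otimes W$.
So the cup product $H^1(C)\otimes W\to H^2(X)$ is injective.
\end{proof}

\section{Conjugates modulo roots of unity}\label{sec-num}

This section concerns algebraic numbers only. Let
$$
\pi:\Qb^\times\to\Qb^\times\otimes_\Z\Q
$$
be the natural map. Its kernel is the group of roots of unity. Its
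target is a $\Q$-vector space with an action of $\cG$, and we write it
additively.

\begin{defn}
The \textit{stable degree} $\delta(\lambda)$ of $\lambda\in\Qb^\times$ is
the cardinality of the $\cG$-orbit of $\pi(\lambda)$.
\end{defn}

\subsection{Sets with few products}
We use two standard results on finite non-empty sets.
\begin{itemize}
\item The Pl\"unnecke--Ruzsa inequality \cite[Cor. 6.29]{TV}: if $S,T$ lie
in a commutative group and $|ST|\leq K|S|$, then $|TTT|\leq K^3|S|$.
\item Freiman's lemma \cite[Lem. 5.13]{TV}: if $Y$ lies in a vector space
over $\Q$ and its affine span has dimension $r$, then
$|Y+Y|\geq(r+1)|Y|-r(r+1)/2$.
\end{itemize}
Since $|Y|\geq r+1$, the second result gives $|Y+Y|\geq(r+2)|Y|/2$.

For $K\geq 1$ put $R(K)=3^{16K^8}$.

\begin{prop}\label{prop-sumset}
Let $S,T\subset\Qb^\times$ be finite non-empty sets whose union is
$\cG$-stable. If $|ST|\leq K\min(|S|,|T|)$, then
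$\delta(\lambda)\leq R(K)$ for every $\lambda\in S\cup T$.
\end{prop}

\begin{proof}
We have $|S|\leq|ST|\leq K|T|$, so $|TTT|\leq K^3|S|\leq K^4|T|$. Let
$T_0$ be a largest fibre of $\pi$ on $T$, and let $Y=\pi(T)$. Then
$|T|\leq|T_0|\,|Y|$. The set $TTT_0$ meets $|Y+Y|$ fibres of $\pi$, each
in at least $|T_0|$ elements. Hence
$$
|T_0|\,|Y+Y|\leq|TTT|\leq K^4|T_0|\,|Y|.
$$
By Freiman's lemma, the linear span of $Y$ has dimension at most $2K^4$.
The same holds for $\pi(S)$.

Thus $\pi(S\cup T)$ generates a free abelian group of rank
$r\leq 4K^4$. The group $\cG$ permutes this finite generating set, so it
acts through a finite subgroup of $\GL_r(\Z)$. By Minkowski's lemma such
a subgroup injects into $\GL_r(\Z/3\Z)$. Every orbit therefore has at
most $3^{r^2}\leq R(K)$ elements.
\end{proof}

\subsection{Traces}

\begin{prop}\label{prop-trace}
Let $\lambda$ be a Weil number, let $O$ be its set of conjugates, and
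let $n\geq 1$. Then
$$
\Bigl|\sum_{\lambda'\in O}(\lambda')^n\Bigr|\leq
2q^{n/2}\,|O|\left(\frac{n\,\delta(\lambda)}{\deg\lambda}\right)^{1/6}.
$$
\end{prop}

\begin{proof}
For $z\in\Qb$ let $\tau(z)$ be the mean of the conjugates of $z$. The map
$\tau$ is $\Q$-linear. Put $\nu=\lambda^n$, so that the sum in question
is $|O|\,\tau(\nu)$. We have $\delta(\nu)=\delta(\lambda)$ and
$\deg\nu\geq(\deg\lambda)/n$.

The conjugates of $\nu$ fall into $\delta(\nu)$ classes modulo roots of
unity, and $\cG$ permutes these classes transitively. So they have a
common size
$$
s=\frac{\deg\nu}{\delta(\nu)}\geq\frac{\deg\lambda}{n\,\delta(\lambda)}.
$$
Write the class of $\nu$ as $\{\nu\zeta_1,\dots,\nu\zeta_s\}$, and put
$z=\frac1s\sum\zeta_i$. Then $\tau(\nu)=\tau(\nu z)$. We apply the
Cauchy--Schwarz inequality to the average of $\sigma(\nu z)$, where
$\sigma$ runs over the Galois group of a sufficiently large finite Galois
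extension of $\Q$. Since $|\sigma\nu|^2=q^n$ and
$|\sigma z|^2=s^{-2}\sum_{i,j}\sigma(\zeta_i/\zeta_j)$, we obtain
$$
|\tau(\nu)|^2\leq\frac{q^n}{s^2}\sum_{i,j}\tau(\zeta_i/\zeta_j).
$$

If $\zeta$ has order $e$, then
$|\tau(\zeta)|\leq 1/\varphi(e)\leq\sqrt{2/e}$, where $\varphi$ is
Euler's function. Fix $j$. The $s$ roots of unity $\zeta_i/\zeta_j$ are
distinct, so those of any given order contribute at most $1$ to
$\sum_i|\tau(\zeta_i/\zeta_j)|$. Those of order greater than $s^{2/3}$
contribute at most $\sqrt2\,s^{-1/3}$ each. The sum over $i$ is therefore
at most $(1+\sqrt2)s^{2/3}$. Hence $|\tau(\nu)|^2\leq 4q^ns^{-1/3}$.
\end{proof}

\section{Cup products of Frobenius eigenvectors}\label{sec-cup}

\subsection{Nef classes}
Let $\theta\in H^2(\cA)=\bigwedge^2V$ be the class of an ample divisor.
For $\phi,\psi\in E_\C$ put
$$
D(\phi)=\alb^\ast\bigl((\textstyle\bigwedge^2\phi)(\theta)\bigr)\in H^2(X),
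\qquad I(\phi,\psi)=\langle D(\phi),D(\psi)\rangle.
$$
The map $D$ is quadratic. The function $I$ is symmetric, and it is a
quadratic form in each variable.

\begin{lem}\label{lem-nef}\hfill
\begin{enumerate}
\item[(a)] In the coordinates given by a $\Q$-basis of $E$, the polynomial
$I$ has rational coefficients. It is non-negative on $E_\R\times E_\R$.
\item[(b)] If finitely many $\phi_i,\psi_j\in E_\R$ satisfy
$I(\phi_i,\psi_j)=0$ for all $i,j$, then $I(\sum\phi_i,\sum\psi_j)=0$.
\item[(c)] Let $\phi,\psi,\chi\in E_\R$ with $\psi\neq 0$. If
$I(\phi,\psi)=I(\psi,\chi)=0$, then $I(\phi,\chi)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
If $\phi=\alpha^\ast$ for an endomorphism $\alpha$ of $\cA$, then
$D(\phi)=(\alpha\circ\alb)^\ast\theta$ is the class of a nef divisor. By
homogeneity, $I$ takes non-negative rational values on $E\times E$. This
implies (a). The zero set of a positive semidefinite quadratic form is a
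linear subspace. Applying this in each variable in turn gives (b).

For (c), note first that $D(\phi)$ is a real linear combination of divisor
classes when $\phi\in E_\R$, because $D$ is quadratic. Next consider the
quadratic form $\phi\mapsto\langle D(\phi),\eta\rangle$, which is defined
over $\Q$. If $\alpha\neq 0$, then $\alpha\circ\alb$ is non-zero on $H^1$
and hence non-constant. So the form is positive on $E-\{0\}$. It is then
positive semidefinite on $E_\R$. Its radical is defined over $\Q$, so it
is positive definite.

We may assume that $\phi,\chi\neq 0$. After rescaling, we may assume that
$D(\phi)$, $D(\psi)$ and $D(\chi)$ all pair to $1$ with $\eta$. Then
$u=D(\phi)+D(\chi)-2D(\psi)$ satisfies $\langle u,\eta\rangle=0$. By
$\S$\ref{ss-Hodge},
$$
0\geq\langle u,u\rangle
=I(\phi,\phi)+I(\chi,\chi)+4I(\psi,\psi)+2I(\phi,\chi).
$$
All terms on the right are non-negative, so they all vanish.
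\end{proof}

\subsection{Linked eigenvalues}
Let $e_\lambda$ be the projection of $V$ onto $V_\lambda$ along the other
eigenspaces. It is a polynomial in $\Frob_q$ with coefficients in $\Qb$,
so $e_\lambda\in E_{\Qb}$. The group $\cG$ acts on $E_{\Qb}$ through the
coefficients, and $\sigma(e_\lambda)=e_{\sigma\lambda}$. In the same way
complex conjugation acts on $E_\C$, and $\bar e_\lambda=e_{\bar\lambda}$.
For a non-real $\lambda\in\Lambda$ put
$$
\epsilon_\lambda=e_\lambda+e_{\bar\lambda}=e_\lambda+e_{q/\lambda}\in E_\R-\{0\}.
$$

\begin{defn}
Two non-real eigenvalues $\lambda,\mu\in\Lambda$ are \textit{linked},
written $\lambda\sim\mu$, if $I(\epsilon_\lambda,\epsilon_\mu)=0$.
\end{defn}

This relation is symmetric, and it is transitive by Lemma
\ref{lem-nef}(c). It need not be reflexive. Since
$\sigma(\epsilon_\lambda)=\epsilon_{\sigma\lambda}$, Lemma
\ref{lem-nef}(a) shows that it is preserved by $\cG$.

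\begin{prop}\label{prop-cup}
If the non-real eigenvalues $\lambda,\mu\in\Lambda$ are not linked, then
$$
m_2(\lambda\mu)\geq\tfrac12\min\bigl(m(\lambda),m(\mu)\bigr).
$$
\end{prop}

\begin{proof}
Let $\rho\in\Lambda$ be non-real and let $0\neq v\in V_\rho$. Say that
$\phi\in E_\R$ is \textit{attached to} $v$ if $\phi=\xi+\bar\xi$, where
$\xi\in\End(V_\rho)\subset E_\C$ has image $\C v$. Such elements exist by
$\S$\ref{ss-Tate}. Conjugation is a semilinear ring isomorphism
$\End(V_\rho)\to\End(V_{\bar\rho})$, so $\bar\xi$ also has rank one. Thus
$\phi\neq 0$, and its image is spanned by $v$ and one vector
$v^\sharp\in V_{\bar\rho}$. It follows that $D(\phi)$ is a multiple of
$v\cup v^\sharp$. Consequently, if $\phi$ is attached to $v$ and $\psi$ is
attached to $w$, then
\begin{equation}\label{eq-iso}
v\cup w=0\ \text{ in }H^2(X)\quad\Longrightarrow\quad I(\phi,\psi)=0.
\end{equation}

Suppose now that $m_2(\lambda\mu)<\frac12\min(m(\lambda),m(\mu))$. We
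show that $\lambda\sim\mu$. All cup products of vectors in $V_\lambda$
with vectors in $V_\mu$ lie in the $\lambda\mu$-eigenspace of $H^2(X)$,
which has dimension at most $m_2(\lambda\mu)$. Let $v\in V_\lambda$ and
$w\in V_\mu$ be non-zero. Since $m_2(\lambda\mu)<m(\lambda)$, there is a
non-zero $v'\in V_\lambda$ with $v'\cup w=0$. Since
$2m_2(\lambda\mu)<m(\mu)$, there is a non-zero $w'\in V_\mu$ with
$v\cup w'=v'\cup w'=0$. In the chain
$$
v,\quad w',\quad v',\quad w
$$
consecutive vectors have zero cup product. By (\ref{eq-iso}) and two
applications of Lemma \ref{lem-nef}(c), we get $I(\phi,\psi)=0$ whenever
$\phi$ is attached to $v$ and $\psi$ is attached to $w$.

Write $e_\lambda$ as a sum of rank one endomorphisms of $V_\lambda$. This
expresses $\epsilon_\lambda$ as a sum of elements attached to vectors of
$V_\lambda$. The same applies to $\epsilon_\mu$. Lemma \ref{lem-nef}(b)
now gives $I(\epsilon_\lambda,\epsilon_\mu)=0$.
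\end{proof}

\begin{prop}\label{prop-linked}
Let $\Sigma\subset\Lambda$ be a non-empty $\cG$-stable set of non-real
eigenvalues such that $\lambda\sim\mu$ for all $\lambda,\mu\in\Sigma$.
Then
$$
\sum_{\lambda\in\Sigma}m(\lambda)\leq 2g(X).
$$
\end{prop}

\begin{proof}
The idempotent
$e=\sum_{\lambda\in\Sigma}e_\lambda=\frac12\sum_{\lambda\in\Sigma}\epsilon_\lambda$
is fixed by $\cG$, so it lies in $E$. By Lemma \ref{lem-nef}(b),
$I(e,e)=0$. Some positive multiple of $e$ equals $\alpha^\ast$ with
$\alpha\in\End_{\F_q}(\cA)$. The morphism $u=\alpha\circ\alb$ is
non-constant and satisfies $\langle u^\ast\theta,u^\ast\theta\rangle=0$.
As $\theta$ and $\eta$ are ample, this number would be positive if
$\dim u(X)\geq 2$. So $u(X)$ is a curve.

Let $X\xrightarrow{f}C\to\cA$ be the Stein factorization of $u$. The
curve $C$ is normal, hence smooth, and $f$ is a pencil. Finally,
$\bigoplus_{\lambda\in\Sigma}V_\lambda=u^\ast H^1(\cA)$ is contained in
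$f^\ast H^1(C)$.
\end{proof}

\subsection{Eigenvalues of large stable degree}

\begin{thm}\label{thm-large}
Let $g=g(X)$. For every $K\geq 1$,
$$
\sum_{\substack{\lambda\in\Lambda\\ \delta(\lambda)>R(K)}}m(\lambda)\ \leq\
\frac{8}{K}\,h^2(X)+4g\sum_{t=1}^{2g}\frac1t.
$$
\end{thm}

\begin{proof}
For an integer $t\geq 1$ put
$$
\Sigma_t=\{\lambda\in\Lambda\ :\ \delta(\lambda)>R(K),\ m(\lambda)\geq t\},
\qquad
\Theta_t=\{\nu\ :\ 2m_2(\nu)\geq t\}.
$$
The left-hand side of the inequality equals $\sum_t|\Sigma_t|$, while
$\sum_t|\Theta_t|=2h^2(X)$. Each $\Sigma_t$ is $\cG$-stable. Its elements
are non-real, because $\delta(\pm\sqrt q)=1$.

Fix $t$ with $\Sigma_t\neq\emptyset$. The relation ``$\lambda=\mu$ or
$\lambda\sim\mu$'' is an equivalence relation on $\Sigma_t$. Call its
classes \textit{blocks}. They are permuted by $\cG$.

Suppose first that some block $\Sigma$ has more than $|\Sigma_t|/2$
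elements. Then $\Sigma$ is $\cG$-stable. In particular it has at least two
elements, so by symmetry and transitivity each of its elements is also
linked to itself. Proposition \ref{prop-linked} gives $t|\Sigma|\leq 2g$.
Hence
\begin{equation}\label{eq-case1}
t\leq 2g\quad\text{and}\quad|\Sigma_t|\leq 4g/t.
\end{equation}

Suppose next that every block has at most $|\Sigma_t|/2$ elements. Let $S$
be a minimal union of blocks with $|S|\geq|\Sigma_t|/4$. By minimality
$|S|<3|\Sigma_t|/4$, so $T=\Sigma_t-S$ also has at least $|\Sigma_t|/4$
elements. No element of $S$ is linked to an element of $T$. Proposition
\ref{prop-cup} therefore shows that $ST\subset\Theta_t$. On the other
hand, the elements of $S\cup T$ have stable degree greater than $R(K)$, so
Proposition \ref{prop-sumset} gives $|ST|>K\min(|S|,|T|)$. Hence
\begin{equation}\label{eq-case2}
|\Sigma_t|\leq\frac4K\,|\Theta_t|.
\end{equation}
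The theorem follows by summing (\ref{eq-case1}) and (\ref{eq-case2}) over
the respective values of $t$.
\end{proof}

\section{Asymptotic number of points}\label{sec-asym}

\subsection{Multiplicities}
So far we have not used that $q$ is fixed. It is needed to show that no
single eigenvalue accounts for a positive proportion of the cohomology.

\begin{lem}\label{lem-mult}
For every $\lambda\in\Lambda$ and every integer $N\geq 1$,
$$
m(\lambda)\leq\frac{24\,h(X)}{N}+8q^{N/2}.
$$
\end{lem}

\begin{proof}
By Poincar\'e duality, the trace of $\Frob_q^n$ on $H^{2d-1}(X)$ is
$q^{n(d-1)}t_n(X)$. The trace formula and Deligne's theorem give
$$
0\leq\#X(\F_{q^n})\leq q^{nd}-q^{n(d-1)}t_n(X)+q^{n(d-1)}h(X).
$$
Write the eigenvalues on $H^1(X)$, with multiplicities, as
$\sqrt q\,e^{i\vartheta_j}$. The inequality becomes
\begin{equation}\label{eq-pos}
\sum_j\cos n\vartheta_j\leq q^{n/2}+q^{-n/2}h(X).
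\end{equation}

The Fej\'er kernel
$\Phi(\vartheta)=1+2\sum_{n=1}^{N-1}(1-n/N)\cos n\vartheta$ is
non-negative, and $\Phi(0)=N$. Write $\lambda=\sqrt q\,e^{i\vartheta_0}$
and put
\begin{align*}
\Psi(\vartheta)&=\Phi(\vartheta-\vartheta_0)+\Phi(\vartheta+\vartheta_0)+2\Phi(\vartheta)\\
&=4+4\sum_{n=1}^{N-1}\Bigl(1-\frac nN\Bigr)(1+\cos n\vartheta_0)\cos n\vartheta.
\end{align*}
Then $\Psi\geq 0$ and $\Psi(\vartheta_0)\geq N$. The coefficient of each
$\cos n\vartheta$ lies in $[0,8]$. By (\ref{eq-pos}),
\begin{align*}
N\,m(\lambda)\leq\sum_j\Psi(\vartheta_j)
&\leq 4h^1(X)+8\sum_{n=1}^{N-1}\bigl(q^{n/2}+q^{-n/2}h(X)\bigr)\\
&\leq 24\,h(X)+8Nq^{N/2},
\end{align*}
where we used $8/(\sqrt q-1)<20$.
\end{proof}

\subsection{The trace on $H^1$}

\begin{proof}[Proof of Theorem \ref{thm-H1}]
Part (i) is immediate from Proposition \ref{prop-pencil}.

For (ii), fix $n$ and write $h=h(X_j)$ and $g=g(X_j)$. If $2g>\sqrt h$,
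then Proposition \ref{prop-pencil} gives $h^1(X_j)\leq 2g+\sqrt h$. Along
such indices $h^1(X_j)=o(h)$, and there is nothing to prove. So we may
assume that $2g\leq\sqrt h$ for all $j$.

Choose positive integers $K$, $M$ and $N$. Let $w(M)$ be the number of
Weil numbers of degree at most $M$. Divide the eigenvalues on $H^1(X_j)$
into three $\cG$-stable sets:
\begin{enumerate}
\item those with $\delta(\lambda)>R(K)$;
\item those with $\delta(\lambda)\leq R(K)$ and $\deg\lambda>M$;
\item those with $\delta(\lambda)\leq R(K)$ and $\deg\lambda\leq M$.
\end{enumerate}
Apply Theorem \ref{thm-large} to the first set, Proposition
\ref{prop-trace} to each $\cG$-orbit in the second, and Lemma
\ref{lem-mult} to each element of the third. This gives
\begin{align*}
q^{-n/2}|t_n(X_j)|\leq{}&\frac{8h}{K}+2\sqrt h\,(1+\log h)
+2h\left(\frac{nR(K)}{M}\right)^{1/6}\\
&+w(M)\left(\frac{24h}{N}+8q^{N/2}\right).
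\end{align*}
Therefore
$$
\limsup_{j\to\infty}\frac{|t_n(X_j)|}{q^{n/2}h(X_j)}\leq
\frac8K+2\left(\frac{nR(K)}{M}\right)^{1/6}+\frac{24\,w(M)}{N}.
$$
Now let $N\to\infty$, then $M\to\infty$, and finally $K\to\infty$.
\end{proof}

\begin{cor}\label{cor-DV}
For any sequence of varieties of dimension $\geq 2$ over $\F_q$ with
$h(X_j)\to\infty$,
$$
-t_1(X_j)\leq\frac{A(q)}{2}\,h^1(X_j)+o(h(X_j)).
$$
\end{cor}

\begin{proof}
It suffices to treat subsequences along which $g(X_j)/h(X_j)$ converges.
If the limit is $0$, use Theorem \ref{thm-H1}(ii). Otherwise, for large
$j$ choose a pencil $X_j\to C_j$ with $g(C_j)=g(X_j)$. These genera tend
to infinity. By Theorem \ref{thm-H1}(i), $H^1(C_j)$ has bounded
codimension in $H^1(X_j)$. Hence
$$
-t_1(X_j)=\#C_j(\F_q)+O(1)\leq(A(q)+o(1))\,g(C_j),
$$
and $2g(C_j)\leq h^1(X_j)$.
\end{proof}

\subsection{Proof of the main results}\label{ss-end}
Put $[r]=1+q+\cdots+q^{r-1}$. By the hard Lefschetz theorem
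\cite[(4.1.1)]{WeilII}, there is a Frobenius-equivariant decomposition
$$
\bigoplus_iH^i(X)\cong\bigoplus_{i=0}^d\ \bigoplus_{r=0}^{d-i}P^i(-r),
$$
where $P^i\subset H^i(X)$ is the primitive part and $P^1=H^1(X)$. Let
$p_i=\dim P^i$. Then
\begin{align}
h(X)&=\sum_{i=0}^d(d-i+1)\,p_i,\label{eq-h}\\
\#X(\F_q)&=\sum_{i=0}^d(-1)^i\,[d-i+1]\,\Tr(\Frob_q\mid P^i).\label{eq-N}
\end{align}
By Deligne's theorem, the $i$-th term of (\ref{eq-N}) has absolute value
at most $\beta_i(d-i+1)p_i$, where
$$
\beta_i=q^{i/2}\,\frac{[d-i+1]}{d-i+1}
=q^{d/2}\,\frac{\sinh((d-i+1)s)}{(d-i+1)\sinh s},\qquad s=\tfrac12\log q.
$$
The function $\sinh(x)/x$ increases for $x>0$, so
$\beta_1>\beta_2>\cdots>\beta_d$. Note that $\beta_2=b_d(q)$.

\begin{proof}[Proof of Theorem \ref{thm-main}]
The term $i=0$ of (\ref{eq-N}) is constant. By Corollary \ref{cor-DV}, the
term $i=1$ is at most $a_d(q)\cdot d\,h^1(X_j)+o(h(X_j))$. By (\ref{eq-h}),
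the terms with $i\geq 2$ add up to at most
$b_d(q)\,(h(X_j)-d\,h^1(X_j))$. This proves (\ref{eq-main}).

For the second claim, take curves $C_j$ of genus $g_j\to\infty$ with
$\#C_j(\F_q)/g_j\to A(q)$. Since $A(q)>0$, we may assume that each has a
rational point. Let $X_j$ be obtained from $C_j\times\p^{d-1}$ by $r_j$
successive blow-ups of rational points. Then
\begin{align*}
h^1(X_j)&=2g_j,\qquad h(X_j)=d(2g_j+2)+(d-1)r_j,\\
\#X_j(\F_q)&=[d]\cdot\#C_j(\F_q)+([d]-1)\,r_j\\
&=(a_d(q)+o(1))\cdot 2dg_j+b_d(q)\cdot(d-1)r_j.
\end{align*}
It remains to choose the $r_j$ so that $2dg_j/h(X_j)\to\kappa$.
\end{proof}

Corollary \ref{cor-surf} is the case $d=2$, since there
$h(X)=2+2h^1(X)+h^2(X)$. We also have
$\WD(X)=\sum_i\beta_i(d-i+1)p_i$. So the upper limit of $\WD(X)/h(X)$ is
$\beta_1=\sqrt q\,[d]/d$, attained by the products $C\times\p^{d-1}$. This
is the value quoted in the Introduction.

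\begin{proof}[Proof of Corollary \ref{cor-Ihara}]
The first claim follows by maximizing the right-hand side of
(\ref{eq-main}) over $\kappa$. If $A(q)\geq 4$, then
$$
a_d(q)\geq\frac{2[d]}{d}\geq\frac{[d]}{d-1}>b_d(q).
$$
In this case, suppose that $h(X_j)\to\infty$ and
$\#X_j(\F_q)/h(X_j)\to a_d(q)$. Theorem \ref{thm-main} forces
$\kappa(X_j)\to 1$. By (\ref{eq-h}), $p_i=o(h(X_j))$ for $i\geq 2$. In
particular $h^2(X_j)=1+p_2=o(h(X_j))$, and (\ref{eq-N}) gives
$$
-t_1(X_j)/h^1(X_j)\to A(q)/2.
$$
By Theorem \ref{thm-H1}(ii), no subsequence of $g(X_j)/h(X_j)$ tends to
$0$. For large $j$ choose a pencil $X_j\to C_j$ with $g(C_j)=g(X_j)$.
Proposition \ref{prop-pencil} shows that the integer $h^1(X_j)-2g(C_j)$
tends to $0$. So $H^1(C_j)\cong H^1(X_j)$ for large $j$. Finally,
$\#C_j(\F_q)=q+1-t_1(X_j)$, and hence $\#C_j(\F_q)/g(C_j)\to A(q)$.
\end{proof}

\end{document}
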